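# Compact generation detects stably Weinstein Liouville domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which Liouville domains become Weinstein after multiplication by a cotangent bundle. Let $X$ be a stably polarized Liouville domain of dimension $2n$, and let $\mathcal C(X)$ be its category of microlocal sheaves of spectra, twisted by the path fibration. We prove that $X\times D^*P$ is homotopic to a Weinstein domain for some closed manifold $P$ if and only if $X$ has no cohomology above degree $n$ and $\mathcal C(X)$ is compactly generated. This is a converse to the generation theorem for Weinstein manifolds.

The main tool turns a morphism of sheaves into a loop of generating functions that avoids an arbitrary closed stop. It is used once to turn a compact generator into a Lagrangian disc, and once to displace what remains after that disc is removed.

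## 1. Introduction

Lazarev, Sylvan and Tanaka [LST] organize stabilized Liouville sectors into an $\infty$-category $\mathcal L\mathrm{iou}^\diamond$, and single out its Weinstein objects for further study. These are the objects for which the structure theorems of wrapped Floer theory are proved, starting with generation by cocores [CDGG, GPS2]. One would therefore like to recognize them. For example, if a Liouville domain has the topology of a Weinstein domain and satisfies the conclusion of the generation theorem, must it be Weinstein?

We show that the answer is yes after stabilization, provided that generation is understood over the sphere spectrum.

Throughout, Liouville manifolds are connected and of finite type. We write $\widehat X$ for the completion of a domain $X$ and $c(X)$ for its core.

**Definition 1.1.** A Liouville domain $X$ is *stably Weinstein* if, for some closed connected manifold $P$, the domain $X\times D^*P$ is homotopic through Liouville domains to a Weinstein domain.

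**Warning 1.2.** In [EOY, BC], stabilization means multiplication by $\mathbb C$, which destroys all Floer-theoretic invariants. Multiplication by a cotangent bundle retains them.

**Construction 1.3.** Suppose $X$ is *stably polarized*: its tangent bundle is stably the complexification of a real bundle. Thicken $X$ to a manifold whose tangent bundle is stably this real bundle. Eliashberg and Gromov showed that tangentially homotopy equivalent Liouville manifolds become symplectomorphic after multiplication by $\mathbb C^2$ ([EG]; see [EOY, §1.3]). So for large $k$ there is an exact symplectomorphism
$$\widehat X\times\mathbb C^{k-1}\cong T^*M_0,$$
where $M_0\simeq X$ is the interior of a compact manifold with boundary.

The contactization of $T^*M_0$ is the open subset $\{\tau>0\}$ of $S^*(M_0\times\mathbb R)$, where $\tau$ is dual to the coordinate $t$ on $\mathbb R$. Let $\Sigma\subset\mathbb C^{k-1}\times\mathbb R$ be a standard Legendrian unknot, and put
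$$\Lambda=c(X)\times\Sigma\subset S^*(M_0\times\mathbb R).$$
We define $\mathcal C(X)$ to be the $\infty$-category of compactly supported sheaves of spectra on $M_0\times\mathbb R$, twisted by the path fibration (Definition 3.1), whose microsupport at infinity lies in $\Lambda$. Our results hold for every choice made here.

**Remark 1.4.** This is a version of the doubling model for microlocal sheaves on the core [NS]. In view of [GPS3], the reader may think of $\mathcal C(X)$, for Weinstein $X$, as modules over a wrapped Fukaya category with universal coefficients. We use no such comparison.

### 1.1. A recognition theorem

Let $P_0$ be the mapping torus of $\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$ acting on $T^2$.

**Theorem A.** *Let $X$ be a stably polarized Liouville domain of dimension $2n$. The following are equivalent.*

1. *$X$ is stably Weinstein.*
2. *For some closed connected $P$, the manifold $\widehat X\times T^*P$ is symplectomorphic to a Weinstein manifold.*
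3. *$H^j(X;\mathcal L)=0$ for all $j>n$ and all local systems $\mathcal L$, and $\mathcal C(X)$ is compactly generated.*

*When these hold, one may take $P=S^k\times T^l\times P_0$ for some $l$.*

Nothing is assumed about the Liouville flow or about the size of the core. The symplectic content of the theorem does not need the cohomological hypothesis:

**Theorem B.** *Suppose $\mathcal C(X)$ is compactly generated. Then for some $l$, the domain $X\times D^*(S^k\times T^l)$ is homotopic to a domain $Z$ containing a Liouville subdomain $Z'$ such that*

1. *$Z$ is obtained from $Z'$ by attaching Weinstein handles of index at least $3$, and*
2. *$c(Z')$ is Hamiltonian displaceable in $\widehat Z$.*

Here are two consequences.

**Corollary 1.5.** *If $X$ satisfies (3) of Theorem A, then in $\mathcal L\mathrm{iou}^\diamond$ it is a retract of a Weinstein manifold.*

So every property of a stabilized invariant that holds for Weinstein manifolds, and passes to retracts, holds for $X$.

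**Corollary 1.6.** *Every contractible Liouville domain of dimension $2n$ that embeds symplectically in $\mathbb C^n$ is stably Weinstein.*

### 1.2. Earlier work

McDuff [Mc], Geiges [Ge] and Mitsumatsu [Mi] found Liouville domains that fail to be Weinstein for topological reasons. Xu [Xu] recently constructed a Liouville manifold that is diffeomorphic, but not symplectomorphic, to a Weinstein manifold. In the other direction, Eliashberg, Ogawa and Yoshiyasu [EOY] proved that $\widehat X\times\mathbb C$ is Weinstein whenever its topology allows. Breen and Christian [BC] refined this for torus bundle domains. These positive results produce flexible structures, for which Floer theory vanishes. Theorem A has no such restriction, and it uses [EOY] for the flexible part of the argument.

The closest work on passing from sheaves of spectra to generating functions is that of Courte and Shende [CS], who classify the generating functions of a fixed smooth Legendrian. Here the Legendrian must be constructed, and it must avoid a closed set that may have large dimension.

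### 1.3. The geometric insights

Suppose a generating function represents the right sheaf, but its Legendrian meets the stop. Rather than cancel the intersections, we add a circle to the fibre variables and arrange that the function strictly increases around the circle at every point lying on the stop. The new Legendrian then misses the stop.

To close up such a loop, the function must be carried back to a lower position. A morphism of sheaves does this. After suspension it becomes an inequality between functions, up to a fibrewise diffeomorphism, and wrapping away from the stop returns us to the start. This is Theorem 4.2.

Several ingredients are borrowed. The circle plays the role it has in Mather's trick [Ma]. Generating functions are wrapped by Chekanov's formula [Ch]. Stable sections are treated as in [KW]. Removing a Lagrangian disc from a domain comes from [EGL, LST2]. Separating two sheets by a displacement in another factor is the idea behind symplectic folding, as in [Gu].

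### 1.4. What is not proved

We give no bound on $\dim P$, and we do not treat domains without a stable polarization. We also do not claim that integral coefficients would suffice.

## 2. Some Liouville geometry

We use the following standard facts.

**Recollection 2.1.**

(a) A homotopy of Liouville domains induces an exact symplectomorphism of completions that preserves the Liouville forms outside a compact set. Any symplectomorphism of Liouville manifolds can be made exact [CE, Ch. 11].

(b) Suppose the backward Liouville flow of an exact symplectic manifold carries a compact set $N$ into its interior after some time. A Lyapunov function then gives a Liouville domain whose core is the maximal invariant subset of $N$. The domain may be chosen to contain any compact set that flows backward into $N$. Families of such data give homotopies.

(c) An exact embedding of a neighbourhood of the core of one Liouville manifold into another extends to arbitrarily large compact sets, after conjugation by the Liouville flows. So isotopy classes of such germs compose. Mutually inverse germs yield an exact symplectomorphism ([EG, Prop. 2.2.A], [EOY, §5]).

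(d) If a compact set invariant under the Liouville flow is displaceable, then conjugating by the flow makes the displacing Hamiltonian arbitrarily $C^0$-small.

**Notation 2.2.** Let $\phi_s$ be the flow of a compactly supported Hamiltonian $H_s$ on $\widehat Z$, and let $\chi:P\to[0,1]$ be smooth. With the appropriate sign,
$$\Theta_\chi(z,q,p)=\big(\phi_{\chi(q)}z,\ q,\ p\pm H_{\chi(q)}(\phi_{\chi(q)}z)\,d\chi\big)$$
is a Hamiltonian diffeomorphism of $\widehat Z\times T^*P$.

### 2.1. From symplectomorphisms to homotopies

**Lemma 2.3.** *Let $\lambda_0$ and $\lambda_1=\lambda_0+dh$ be finite type Liouville forms on a manifold $V$. Then the domains of $\lambda_0+p\,d\theta$ and $\lambda_1+p\,d\theta$ in $V\times T^*S^1$ are homotopic. Given a compact $C\subset V$, the homotopy may consist of domains in $V\times T^*S^1$ containing $C\times S^1$, with forms differing by exact forms.*

*Proof.* Write $Z_i$ and $\varphi_i$ for the Liouville fields and flows. Choose $C\Subset X_0\Subset X_1\Subset N\Subset X_1'$, where $X_0,N$ are domains for $\lambda_0$ and $X_1,X_1'$ are domains for $\lambda_1$. Choose $T$ with $\varphi_i^{-T}(X_1')\subset X_i$ for $i=0,1$. If $a,b\ge0$ and $a+b=2T$, then one of them is at least $T$, so
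$$\varphi_0^{-a}\varphi_1^{-b}(N)\subset\operatorname{int}N.$$

Identify $S^1$ with $\mathbb R/2T\mathbb Z$. For $\beta:S^1\to[0,1]$, the form $\lambda_0+d(\beta h)+p\,d\theta-dp$ has Liouville field
$$(1-\beta)Z_0+\beta Z_1+\partial_\theta+(p+\beta'h)\partial_p .$$
Let $\beta$ be a sharp smoothing of the indicator function of $[a,2T]$. The backward return map to $\theta=0$ is then close to $\varphi_0^{-a}\varphi_1^{-b}$, and the backward flow contracts $p$. Points of $C\times S^1$ reach $\theta=0$ inside $N$.

Apply Recollection 2.1(b) as $a$ runs from $2T$ to $0$. At both ends the term $dp$ can be scaled away. ∎

### 2.2. Displaceable cores

Say that a domain of dimension $2N$ is *half-dimensional* if its cohomology with all local coefficients vanishes above degree $N$.

**Proposition 2.4.** *If $Z$ is half-dimensional and $c(Z)$ is displaceable in $\widehat Z$, then $\widehat Z\times T^*P_0$ is exact symplectomorphic to a Weinstein manifold.*

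*Proof.* The manifold $W_0=P_0\times[-1,1]$ is a Liouville domain with $c_1=0$ [Ge, Mi]. The domain $Z\times W_0\times D^2$ is half-dimensional and has the same fundamental group as its boundary. By Poincaré duality and Wall's theorem [Wa], it has a Morse function whose indices are at most half its dimension.

By [EOY, Theorems 1.1 and 1.3], a Liouville manifold $\widehat V\times\mathbb C$ of dimension at least six with such a Morse function is symplectomorphic to a Weinstein manifold. The Weinstein structure has the given Morse function [EOY, §5], so it is of finite type. It therefore suffices to identify $\widehat Z\times T^*P_0$ with $\widehat Z\times\widehat W_0\times\mathbb C$.

Both $\widehat W_0\times\mathbb C$ and $T^*P_0$ are diffeomorphic to $P_0\times\mathbb R^3$. Since $H^2(P_0)\cong\mathbb Z$ has no torsion, almost complex structures inducing a given orientation are classified by $c_1$. So there is a formal symplectomorphism $\gamma$ between the two.

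Gromov's $h$-principle for the open hypersurface $\widehat W_0\times\{0\}$ gives an exact embedding $g:W_0\times D^2\to T^*P_0$ formally isotopic to $\gamma$ [EOY, §§3, 5]. By the Gromov–Lees theorem [EM], there is a generic path of exact Lagrangian immersions $i_s:P_0\to T^*P_0$ from the zero section to an immersion inside the image of $g$.

There are no triple points, and the ordered double points $(s,q,q')$ form a compact oriented $1$-manifold. The free involution exchanging $q$ and $q'$ reverses its orientation, because $\dim P_0$ is odd. Hence it preserves no component. So we can choose functions $\chi_s:P_0\to[0,1]$, with $\chi_0=0$, that equal $0$ near one point of each double pair and $1$ near the other.

Extend $i_s$ to exact immersions $I_s$ of a neighbourhood of the zero section. Displace $c(Z)$ by a small Hamiltonian and put
$$j_s=(\mathrm{id}\times I_s)\circ\Theta_{\chi_s}.$$
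Two points of $c(Z)\times P_0$ with the same image must lie over a pair close to a double point. Their $\widehat Z$-components then lie in $c(Z)$ and $\phi_1c(Z)$, which are disjoint. So $j_s$ is an isotopy of exact embeddings near the core.

It starts at the inclusion and ends at a map $(\mathrm{id}\times g)\circ f$. Thus $f$ is a right inverse to $\mathrm{id}\times g$, and is formally isotopic to $\mathrm{id}\times\gamma^{-1}$. The other composite is then formally isotopic to the inclusion. The one-parameter $h$-principle for the hypersurface $Z\times W_0\times\{0\}$ makes it Hamiltonian isotopic to the inclusion, as in [EOY, §5]. Apply Recollection 2.1(c). ∎

**Proposition 2.5.** *Let $Z'\subset Z$ satisfy the two conclusions of Theorem B, and suppose $Z$ is half-dimensional. Then $Z\times D^*(T^2\times P_0)$ is homotopic to a Weinstein domain.*

*Proof.* Give $T^*S^1$ the Weinstein structure with a critical point $\theta_0$ of index $0$ and a critical point $\theta_1$ of index $1$. Let $Z''\subset Z\times D^*S^1$ be the subdomain with core
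$$c''=\big(c(Z')\times S^1\big)\cup\big(c(Z)\times\{\theta_0\}\big).$$
Its complement consists of the products of the given handles with the $1$-handle. These are Weinstein handles of index at least $4$. Hence $Z''$ has the same fundamental group as $Z\times S^1$, and it is half-dimensional. Its completion is
$$\widehat Z''=(\widehat Z\times T^*S^1)\setminus\big((\widehat Z\setminus\widehat Z')\times T^*_{\theta_1}S^1\big).$$

Choose a Morse function $f$ on $S^1$ with no critical point at $\theta_0$ or $\theta_1$. Translation by $df$ preserves $\widehat Z''$. The translate of $c''$ meets $c''$ only in $c(Z')\times\operatorname{Crit}f$.

Let $\chi$ equal $1$ near $\operatorname{Crit}f$ and vanish outside a small neighbourhood of it. For a sufficiently small Hamiltonian displacing $c(Z')$ in $\widehat Z$, the map $\Theta_\chi$ removes these intersections and creates no others. Its isotopy is supported in $\widehat Z''$. So $c''$ is displaceable in $\widehat Z''$.

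By Proposition 2.4 and Lemma 2.3, $Z''\times D^*(P_0\times S^1)$ is homotopic to a Weinstein domain. Now reattach the remaining handles, multiplied by $D^*(P_0\times S^1)$. ∎

### 2.3. Stabilizations as stopped cotangent bundles

Fix $j\ge1$, and put $Y=X\times D^*T^j$ and $M=M_0\times T^j\times\mathbb R$. For a vector field $V$ on $M$, let $\lambda_V$ be the Liouville form on $T^*M$ whose Liouville field is the Euler field plus the cotangent lift of $V$. We take $V$ to vanish on a large compact domain $M_c$ and to push its complement slowly to infinity. Then $\lambda_V$ has finite type, with core $M_c$.

**Proposition 2.6.** *Let $\Lambda'\subset S^*M$ be the image of $\Lambda\times T^j$ under a compactly supported contact isotopy. For $M_c$ large, there is an exact symplectomorphism*
$$\Psi:\widehat Y\times\mathbb C^k\to(T^*M,\lambda_V)$$
*that preserves the Liouville forms outside a compact set and carries the ideal boundary of $c(Y)\times\mathbb R^k$ to $\Lambda'$.*

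*Proof.* For any Liouville manifold $\widehat U$, the hypersurface $\{\operatorname{Re}w=1\}\subset\widehat U\times\mathbb C$ embeds the contactization of $\widehat U$ in the ideal boundary. In particular $\mathbb C^{k-1}\times\mathbb R\subset S^{2k-1}$. A contact isotopy of $S^{2k-1}$ carries the boundary of $\mathbb R^k$ to $\Sigma$. It lifts to $\widehat Y\times(\mathbb C^k\setminus0)$, so we may replace the ideal boundary of $c(Y)\times\mathbb R^k$ by $\Lambda\times T^j$.

Apply Lemma 2.3 to the two Liouville forms on $\widehat X\times\mathbb C^{k-1}\cong T^*M_0$, using one circle of $T^j$, with $C$ containing a neighbourhood of the projection of $\Lambda$. Multiply by the remaining factors. Then deform the resulting form on $T^*M$ to $\lambda_V$ by changing the vector field. This keeps $\{\tau=1\}$ transverse to the Liouville field.

Throughout this homotopy the forms change by exact forms. So a fixed contact neighbourhood of $\Lambda\times T^j$ embeds in all the ideal boundaries, varying continuously. Gray's theorem and contact isotopy extension give $\Psi$ for $\Lambda\times T^j$. Finally, compose with the Hamiltonian lift of the given isotopy. ∎

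## 3. Sheaf-theoretic tools

### 3.1. Conventions

Sheaves take values in spectra, and $\mathbb S$ denotes the constant sphere. We write $\mathrm{Sh}_K$ for sheaves with microsupport in a closed conic set $K$. The theory of [KS] is valid for compactly generated coefficients [RS, Ku, Zh]. Besides non-characteristic deformation, involutivity and the standard microsupport estimates, we use four results.

**(S1)** A contact isotopy of $S^*N$ acts on sheaves and moves microsupports accordingly. A family of sheaves whose microsupport follows the isotopy is determined by one member. Inequalities of Hamiltonians give continuation maps [GKS]. We write $K_H$ for the time-one functor of $H$.

**(S2)** Let $\Omega\subset S^*N$ be open, and let $L$ be the left adjoint to the inclusion of sheaves with no microsupport in $\Omega$. There is an increasing sequence of Hamiltonians $H_i\geq0$, compactly supported in $\Omega$, with $LF=\operatorname{colim}K_{H_i}F$. For every such Hamiltonian, $L$ inverts $F\to K_HF$ ([Ku, Theorem 1.2], [Zh, Theorem 4.3]).

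**(S3)** Suppose, for $i=1,2$, that $F_i$ is left orthogonal to all sheaves with no microsupport in a conic open set $U_i$. Then $F_1\boxtimes F_2$ has the same property for $U_1\times U_2$ [Zh, Theorem B].

**(S4)** In a filtered colimit of dualizable stable categories, along functors whose right adjoints preserve colimits, every compact object comes from a compact object at a finite stage ([Ra, §2], [St, Theorem 3.3.5]).

The local sections of a submersion $U\to N$ form a sheaf of spaces whose stalks are the fibres. Morphisms between such sheaves are represented by fibrewise maps. We write $\mathbb S[U]$ for the suspension spectrum of this sheaf, so that $\operatorname{Hom}(\mathbb S[U],F)$ is the spectrum of sections of the pullback of $F$ to $U$.

### 3.2. Twisted sheaves

**Definition 3.1.** Let $M$ be a connected pointed manifold, and regard its path fibration as a locally constant sheaf of spaces $\mathcal P$. Then $\mathrm{Sh}^{tw}(M)$ is the stabilization of the category of sheaves of spaces over $\mathcal P$.

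Over a ball, a twisted sheaf is a sheaf with values in $\mathrm{Fun}(\Omega M,\mathrm{Sp})$. This defines its microsupport. The kernels in (S1) are supported near the diagonal for short times, so (S1) also holds for twisted sheaves.

Twisted local systems on a connected manifold are just spectra. Hence, for closed connected $P$, pullback gives
$$\mathrm{Sh}^{tw}_K(M)\simeq\mathrm{Sh}^{tw}_{K\times0_P}(M\times P).\tag{3.1}$$

We also need a description by ordinary sheaves. Using the flows of small vector fields, choose $\sigma:M\times\mathbb R^r\to M$ such that $\sigma(\cdot,0)=\mathrm{id}$, each $\sigma(\cdot,w)$ is a diffeomorphism, and each $\sigma(q,\cdot)$ is a submersion. Put $E_m=(\mathbb R^r)^m$. Iterating $\sigma$ gives maps $u_m:M\times E_m\to M$ compatible with the inclusions $E_m\subset E_{m+1}$.

**Lemma 3.2.** *Let $q$ be the base point, and let $K_m\subset T^*E_m$ be the pullback of $K$ by $u_m(q,\cdot)$. Then*
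$$\mathrm{Sh}_K^{tw}(M)\simeq\lim_m\mathrm{Sh}_{K_m}(E_m),$$
*the limit being along restriction.*

*Proof.* The map $E_\infty\to M$ is a Serre fibration: subdivide a compact family of paths into short steps, and use one new factor $\mathbb R^r$ for each step. Its total space is contractible, so it models $\mathcal P$. Thus $\mathcal P$ is the colimit of the sheaves of sections of the $E_m$. By descent, $\mathrm{Sh}^{tw}(M)$ is the limit of the stabilized slices over these sheaves.

The $m$th slice is the category of sheaves on $E_m$ that are locally constant along the fibres. Indeed, both satisfy descent on $E_m$, and they agree on product charts. These charts also show that the microsupport conditions correspond. ∎

The restrictions in the lemma are non-characteristic, so they preserve limits and colimits.

### 3.3. A finite test for vanishing

Fix a compact subset of $M$, a positive contact flow $T_s$ on $S^*M$, and $\epsilon>0$. Call a twisted sheaf $F$ *gapped* if it is supported in the compact set, and its microsupport at infinity is disjoint from its image under $T_{-s}$ for $0<s\le\epsilon$. Objects of $\mathcal C(X)$ are gapped for translation in $t$, since $\Sigma$ has no short Reeb chords.

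**Lemma 3.3.**

1. *If $F$ is gapped and the continuation map $T_{-\epsilon}F\to F$ is null, then $F=0$.*
2. *There are finitely many pairs of concentric geodesic balls $O_i\Subset O_i'$ with the following property: if $F$ is gapped and all restrictions $F(O_i')\to F(O_i)$ are null, then $F=0$.*

*Proof.* (1) By non-characteristic deformation, $\operatorname{Hom}(T_{-s}F,F)$ is independent of $s\in(0,\epsilon]$. Also $F=\operatorname{colim}_{s\to0}T_{-s}F$. So the continuation map corresponds to the identity of $F$.

(2) Let $\gamma_r$ be the negative geodesic flow, so that $\gamma_rF$ has stalks $\Gamma(\overline B(x,r);F)$. Put $d=\dim M$. For small $\rho$, the map in (1) factors through $\gamma_{(d+1)\rho}F\to F$.

Over $B(x,\rho/4)$, the map $\gamma_{(i+1)\rho}F\to\gamma_{i\rho}F$ factors through the map of constant sheaves given by
$$F\big(B(x,i\rho+\tfrac23\rho)\big)\to F\big(B(x,i\rho+\tfrac13\rho)\big).$$
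Take these pairs of balls, for $0\le i\le d$ and for $x$ in a sufficiently dense finite set. Under the hypothesis, all $d+1$ maps are locally null.

A composite of a map null on $U$ and a map null on $U'$ is null on $U\cup U'$. Any cover of $M$ is refined by $d+1$ families of disjoint open sets. So the composite of our $d+1$ maps is null, and (1) applies. ∎

### 3.4. The easy direction

**Proposition 3.4.** *If $\widehat X\times T^*P$ is symplectomorphic to a Weinstein manifold, then $\mathcal C(X)$ is compactly generated.*

*Proof.* By (3.1), we may replace $\Lambda$ by $\Lambda\times P$ and work on $M=M_0\times P\times\mathbb R$. Put $\widehat H=\widehat X\times T^*S^{k-1}\times T^*P$. A neighbourhood of $\Lambda$ is a neighbourhood of $c(H)\times\{0\}$ in the contactization $\widehat H\times\mathbb R$. The Liouville flow lifts to a contact flow contracting $\widehat H\times\mathbb R$ onto $\Lambda$. So any compact part of $\widehat H\times\mathbb R$ embeds in $S^*M$ with $\Lambda$ in its given position.

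By hypothesis, $\widehat H$ has a Weinstein form $\lambda'=\lambda+dh$. Use the coordinate $t'=t-h$. Choose a $\lambda'$-domain $H'$ with $\Lambda\subset N=H'\times[-A,A]$, and embed a neighbourhood of $N$ in $S^*M$. Let $\psi_s$ be a compactly supported contact flow that acts on $N$ by the backward $\lambda'$-flow and by $t'\mapsto e^{-s}t'$.

The sets $\psi_s(\Lambda)\subset N$ are graphs over subsets of $H'$. So the sheaves $\psi_sF$, for $F\in\mathcal C(X)$ and $s\geq0$, are all gapped for one positive flow extending $\partial_{t'}$. As $s\to\infty$, these sets approach the core of $\lambda'$, which is a finite union of isotropic submanifolds.

By Sard's theorem, between each pair of balls in Lemma 3.3 there is a concentric ball $O_i''$ whose boundary conormals miss this core. For large $s$ they also miss $\psi_s(\Lambda)$. The functors
$$F\mapsto(\psi_sF)(O_i'')\in\mathrm{Fun}(\Omega M,\mathrm{Sp})$$
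then agree with sections over the closed balls, so they preserve limits and colimits. They are jointly conservative by Lemma 3.3. Their left adjoints produce compact generators. ∎

## 4. Loops of generating functions

Let $B=\mathbb R^N$, with coordinate $q$. Let $\mathfrak f$ be any closed subset of $\{\tau>0\}\subset S^*(B\times\mathbb R)$. Let $L$ be the localization (S2) for the open set $\{\tau>0\}\setminus\mathfrak f$.

**Definition 4.1.** A function $f:B\times\mathbb R^m\to\mathbb R$ is *tame* if, outside a compact set, it equals a constant plus a quadratic form $Q(q,x)$ for which $x\mapsto dQ(0,x)$ is injective.

An *$\mathfrak f$-point* of $f$ is a point where $\partial_xf=0$ and the covector $dt-\partial_qf\,dq$ at $(q,f)$ lies in $\mathfrak f$.

We write $U(f)=\{(q,x,t):t<f(q,x)\}$, a submersion over $B\times\mathbb R$, and
$$\mathcal S(f)=\operatorname{fib}\big(\mathbb S[U(f)]\to\mathbb S\big).$$

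An inequality $f\le f'$ induces a map $\mathcal S(f)\to\mathcal S(f')$. Adding $-|z|^2$ in new fibre variables does not change $\mathcal S(f)$. Adding $|y|^2$, with $y\in\mathbb R^\kappa$, replaces the fibres of $U(f)$ by their joins with $S^{\kappa-1}$, and so shifts $\mathcal S(f)$ by $\kappa$.

**Theorem 4.2.** *Let $f$ be tame, with a compact set of $\mathfrak f$-points. Suppose there is $f_-\le f$, equal to $f$ outside a compact set, with $L\mathcal S(f_-)=0$. Let $\delta_0>0$, and let*
$$e:\mathcal S(f+\delta_0)\to L\mathcal S(f)$$
*be any morphism. Then there is a smooth function $G$ on $B\times\mathbb R^m\times\mathbb R^{m'}\times S^1$ with the following properties.*

1. *Outside a compact set, $G$ is the sum of the constant and quadratic form of $f$ and a nondegenerate quadratic form on $\mathbb R^{m'}$.*
2. *$G$ has no $\mathfrak f$-points, where $\theta\in S^1$ counts as a fibre variable.*
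3. *Suppose $F=LF$ and $\operatorname{Hom}(\mathbb S,F)=0$. Let $\beta:\mathcal S(f+\delta_0)\to F$ be a morphism, and let $\beta_0:L\mathcal S(f)\to F$ be induced by its restriction to $\mathcal S(f)$. If $\beta_0e\simeq\beta$, then that restriction factors through a shift of $\mathbb S[U(G)]$.*

### 4.1. Wrapping a generating function

**Lemma 4.3.** *Let $f$ be tame, and let $H\ge0$ be compactly supported in $\{\tau>0\}\setminus\mathfrak f$. There is an increasing family $F_s$, $s\in[0,1]$, with $F_0=f+|y|^2-|z|^2$, such that:*

1. *$F_s-F_0$ is bounded, has bounded derivatives, and vanishes for $(q,x)$ outside a compact set;*
2. *the $\mathfrak f$-points of $F_s$ are those of $F_0$, and $F_s=F_0$ near them;*
3. *up to shift, $\mathcal S(F_0)\to\mathcal S(F_1)$ is the continuation map $\mathcal S(f)\to K_H\mathcal S(f)$.*

*Proof.* We use Chekanov's formula, subdividing the flow into short steps. Below we only need $f-Q$ to have bounded derivatives, so the steps can be iterated.

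Use jet coordinates, in which $(q,p,t)$ denotes the covector $dt-p\,dq$. A short step of the flow has the form
$$(q+w,\ p,\ g+pw)\longmapsto\big(q,\ (1+h_g)p+h_q,\ g+h\big),\qquad w=\frac{h_p}{1+h_g},$$
for a small function $h=h_s(q,p,g)$ supported in $\operatorname{supp}H$. The derivative $\partial_sh_s$ is the value of $H$ at the image point.

Put $g=f(q+w,x)-pw$, with new fibre variables $(w,p)$. The fibre-critical points of $g+h_s(q,p,g)$ generate the image, under this step, of the set generated by $f$. The fibrewise substitution
$$p'=p-\int_0^1\partial_qf(q+aw,x)\,da$$
turns $g$ into $f(q,x)-p'w$.

Multiply the term $h_s$ by a slowly varying cutoff in $(x,w)$. This creates no fibre-critical points. Indeed, where the term is nonzero, $q$ and $p$ are bounded, and the $p$-equation bounds $w$. The other equations then bound $df(q+w,x)$, and hence bound $x$. This proves (1). Since $h_s$ vanishes near $\mathfrak f$, we also get (2).

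The same bound shows that the fibre at infinity contributes only covectors with $\tau=0$ in the estimate for non-proper direct images [GS, Theorem 1.16]. So the microsupport of the family $\mathcal S(F_s)$ follows the flow of $H$. Now (S1) gives (3). ∎

### 4.2. Proof of Theorem 4.2

Choose a closed ball $N\subset B\times\mathbb R^m$ whose interior contains the $\mathfrak f$-points and $\operatorname{supp}(f-f_-)$. Choose $\chi$ with values in $[0,1]$, supported in $\operatorname{int}N$ and equal to $1$ near the $\mathfrak f$-points.

Choose $\chi'\ge0$, compactly supported, positive on $\partial N$ and zero near the $\mathfrak f$-points. Take it so small that the functions $f-s\chi'$, $s\in[0,1]$, all have the same $\mathfrak f$-points. Put
$$f^\delta=f-\chi'+\delta\chi,\qquad f^*=f^{\delta_0/2}.$$

**Step 1: from a morphism to a map.** For any function $g$, the boundary map $\mathbb S\to\mathcal S(g)[1]$ has a tautological null-homotopy after pullback to $U(g)$. Define $\gamma:N\to B\times\mathbb R$ by $\gamma(q,x)=(q,f^*(q,x))$. The graph of $f^*$ lies in $U(f+\delta_0)$, and over $\partial N$ it lies in $U(f_-)$.

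Since $L\mathcal S(f_-)=0$, the morphism $e$ is canonically compatible with the maps from $\mathcal S(f_-)$. So $e$ gives a null-homotopy of the boundary class in $\Gamma(N;\gamma^*L\mathcal S(f)[1])$, extending the tautological one over $\partial N$.

Sections over compact sets commute with filtered colimits. By (S2), we may therefore replace $L\mathcal S(f)$ by $K_H\mathcal S(f)$ for a single $H$. Take $F_s$ from Lemma 4.3, with $y\in\mathbb R^\kappa$.

The shifted boundary class is represented by a large sphere $S^{\kappa-1}$ in the $y$-coordinates. Thus we have a stable contraction of this sphere in the fibres of $U(F_1)$, parametrized by $N$ and standard over $\partial N$. By the Freudenthal theorem on stalks, the sheaf of stable contractions is the colimit, over suspensions, of the sheaves of actual contractions. Compactness lets us pass to a finite stage again.

Add the corresponding squares to all the $F_s$, and keep the notation $y\in\mathbb R^\kappa$. For a large disc $D^\kappa$, we obtain a smooth map over $B$,
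$$\varphi:N\times D^\kappa\to\{(q,x,y,z)\},\qquad F_1\circ\varphi>f^*,$$
which equals the inclusion $\iota(q,x,y)=(q,x,y,0)$ near the boundary. Extend it by $\iota$.

The sets $U(g)$ are closed under lowering $t$. So a section below the graph of $f^*$ is determined, up to contractible choice, by its values on the graph. Hence, for $\delta\le\delta_0/2$ and small $\epsilon$, the map $\varphi$ induces the $\kappa$-fold suspension of $e|_{\mathcal S(f^\delta)}$ on $\mathcal S(f^\delta+\epsilon|y|^2)$.

**Step 2: from a map to an inequality.** Add enough further negative squares to the $F_s$ to record the fibre components of $\iota-\varphi$. For small $\mu>0$, consider the fibrewise maps
$$\big(\iota,\ s\mu(\iota-\varphi)\big)\qquad\text{and then}\qquad\big((1-s)\iota+s\varphi,\ \mu(\iota-\varphi)\big),\qquad s\in[0,1].$$
They are all embeddings, since $\iota$ is a linear combination of their two components. From now on, $z$ denotes all the negative variables.

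Extend these embeddings to a compactly supported fibrewise isotopy $\Phi_s$, starting at the identity. It may be taken to be the identity near the part of $\{z=0\}$ lying outside $\operatorname{int}(N\times D^\kappa)$. Put $\Phi=\Phi_1$, and
$$g^0=f^\delta+\epsilon|y|^2-C|z|^2,\qquad g^1=F_1\circ\Phi.$$

For $\mu$ and $\epsilon$ small, $g^1>g^0$ on $N\times D^\kappa\times\{0\}$. Near the rest of $\{z=0\}$ we have $g^1\ge g^0$, because $\Phi=\mathrm{id}$ there, and either $f^\delta\le f$ or $|y|$ is large. The same reasoning applies off a compact set. Taking $C$ large handles the remaining points, which form a compact set away from $\{z=0\}$.

So $g^0\le g^1$ everywhere, strictly on $N\times D^\kappa\times\{0\}$, for every $\delta\le\delta_0/2$.

**Step 3: the loop.** Define a path $R_\sigma$, $\sigma\in[0,1]$, from $g^1$ to $f-\chi'+\epsilon|y|^2-C|z|^2$. First undo $\Phi$. Then run $F_s$ backward. Finally, rescale the squares and subtract $\chi'$. Keep the path constant near its two ends.

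In the coordinates given by the current $\Phi_s$, all the $R_\sigma$ have the same $\mathfrak f$-points, and $\partial_\sigma R_\sigma=0$ at all nearby fibre-critical points. In those coordinates, add $\sigma\delta\chi$. For $\delta$ small, the $\mathfrak f$-points of the new path stay in the region where $\chi=1$ and $R_\sigma$ is stationary. So its $\sigma$-derivative is $\delta>0$ at every $\mathfrak f$-point. This *return path* runs from $g^1$ to $g^0$.

Close it up by linear interpolation from $g^0$ to $g^1$. The derivative along this segment is $g^1-g^0\ge0$. Where it vanishes, $g^0$ and $g^1$ agree to first order. An $\mathfrak f$-point there would be an $\mathfrak f$-point of $g^0$, but at those points the inequality is strict.

So the derivative around the loop is positive at every $\mathfrak f$-point of every slice. This persists when we smooth the two corners on short arcs. The resulting function $G$ has no $\mathfrak f$-points, since they would require $\partial_\theta G=0$.

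Rescale $y$ and $z$, depending on $\theta$, so that their quadratic form is constant. Then cut off the non-quadratic part slowly for large $(y,z)$. The gradient of that quadratic form dominates in this region. So the cutoff creates no fibre-critical points and does not change $\mathbb S[U(G)]$. This proves (1) and (2).

**Step 4: the factorization.** Choose $\delta$ so small that the translate of $H$ by $\delta'=2\delta$ is still supported away from $\mathfrak f$. By (S2), the restriction of $\beta$ to $\mathcal S(f+\delta')$ extends uniquely to $\mathcal S(F_1+\delta')[-\kappa]$. As $\operatorname{Hom}(\mathbb S,F)=0$, we may pass freely between $\mathcal S(g)$ and $\mathbb S[U(g)]$ when mapping to $F$.

Cut the circle at a slice of the return path just before it reaches $g^0$. This slice has the same form as $g^0$, with a smaller $\delta$. Map the cut-open family into $U(F_1+\delta')$, using $\Phi$ until the return path begins and the current $\Phi_s$ afterwards.

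At the two ends, this gives $\Phi$ and the inclusion. Their composites with the extension of $\beta$ are the restrictions of $\beta_0e$ and of $\beta$, by Step 1. These are homotopic by hypothesis. So we obtain a map $\mathbb S[U(G)][-\kappa]\to F$.

A slice near the start of the return path contains $\Phi^{-1}U(F_0)$. On this subset our map is the restriction of $\beta$ to $\mathcal S(f)$. This proves (3). ∎

## 5. From a compact generator to a disc

**Theorem 5.1.** *Suppose $\mathcal C(X)$ is compactly generated. For some $j\geq1$, there is a smoothly embedded ball $\Omega\subset M_0\times T^j\times\mathbb R$ whose outward conormal misses $\Lambda\times T^j$, and such that the pullback of every nonzero $F\in\mathcal C(X)$ has $F(\Omega)\ne0$.*

Rescale so that $\Lambda$ lies in $|t|\le1$, and choose the base point of $M_0$ outside the projection of $\Lambda$. Let $\mathcal C_m$ be the category of sheaves on $E_m\times\mathbb R$ that vanish for $t\ll0$ and have microsupport at infinity in the pullback $\Lambda_m$ of $\Lambda$.

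Such sheaves are locally constant near $\{0\}\times\mathbb R$ and for $t>1$. So they are supported in $|t|\le1$. By Lemma 3.2, $\mathcal C(X)=\lim\mathcal C_m$.

Write $L_m$ for the left adjoint to the inclusion of $\mathcal C_m$ into all sheaves. Objects of $\mathcal C_m$ have $\tau\geq0$ on their microsupport and bounded support in $t$, so their direct image to $E_m$ vanishes. Hence:

($*$) *$L_m$ depends only on the restriction of a sheaf to $|t|<2$, and it kills sheaves that are independent of $t$ there.*

### 5.1. A single generator at a finite stage

**Lemma 5.2.** *There are $m$ and a compact $A\in\mathcal C_m$ such that every nonzero $F\in\mathcal C(X)$ has a deck translate whose pullback to $E_m\times\mathbb R$ is not right orthogonal to $A$.*

Here deck translation is the action of $\Omega M_0$ induced by its action on the path fibration.

*Proof.* For a ball $O$ with a chosen lift to the path fibration, let $A_O\in\mathcal C(X)$ corepresent sections over $O$. For the pairs in Lemma 3.3, restriction factors through $\Gamma(\overline O_i;-)$, which preserves colimits. Writing $A_{O_i'}$ as a filtered colimit of compact objects, we see that $A_{O_i}\to A_{O_i'}$ factors through a compact object $A_i$.

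If all deck translates of $F$ are right orthogonal to $\bigoplus A_i$, then each $F(O_i')\to F(O_i)$ factors through zero in $\mathrm{Fun}(\Omega M_0,\mathrm{Sp})$. So $F=0$.

Each $\mathcal C_m$ is dualizable, being a retract of a category of sheaves. Also $\mathcal C(X)$ is their colimit along the left adjoints to restriction. By (S4), $\bigoplus A_i$ comes from a compact $A\in\mathcal C_m$. ∎

### 5.2. Approximation by a generating function

We apply Section 4 with $B=E_m$ and $\mathfrak f=\Lambda_m$. Put $f_-=-|x|^2-3$.

**Lemma 5.3.** *If $f=f_-$ outside a compact set, then $L\mathcal S(f)=L_m\mathcal S(f)$.*

*Proof.* We must show that $F=L\mathcal S(f)$ lies in $\mathcal C_m$. It is a colimit of sheaves that have $\tau\geq0$ on their microsupport and vanish for $t\ll0$. The proper direct images of these sheaves to $B$ vanish, so the same is true of $F$.

For $t<-1$, the microsupport of $F$ lies in $\{\tau=0\}$, so $F$ is independent of $t$ there. The vanishing of its proper direct image then forces $F=0$ for $t<-1$.

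Near a nonzero covector with $\tau=0$, the microsupport of $F$ is contained in $\{\tau=0\}$. By involutivity, it is invariant there under translation in $t$. Translating to $t<-1$ shows that it contains no such covector. ∎

**Lemma 5.4.** *After shifting $A$, there are $f\ge f_-$, equal to $f_-$ outside a compact set, a number $\delta_0>0$, and maps*
$$\alpha:A\to L\mathcal S(f),\qquad\beta:\mathcal S(f+\delta_0)\to A$$
*with $\beta_0\alpha\simeq\mathrm{id}_A$.*

*Proof.* A sheaf of spectra is a filtered colimit of desuspensions of suspension spectra. A sheaf of spaces is a filtered colimit of finite colimits of open sets.

Each such finite colimit is represented by an open subset $W\subset(B\times\mathbb R)\times\mathbb R^a$. Indeed, given fibrewise maps $W_1\leftarrow W_0\to W_2$, thicken $W_0$ to a neighbourhood of their joint graph, and thicken $W_1,W_2$ by the other coordinates. The maps become inclusions, and the pushout is represented by
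$$\big(W_1\times(-2,-1)\big)\cup\big(W_0\times(-2,2)\big)\cup\big(W_2\times(1,2)\big).$$
By compactness, a shift of $A$ is a retract of $L_m\mathbb S[W]$ for some such $W$.

Regard $W$ as an open subset of $B\times\mathbb R^{a+1}$, and its old coordinate $t$ as a function $h$ on it. Put $U=\{(w,t):t<h(w)\}$. Sections of $A$ propagate downward in $t$, so $\mathbb S[W]\to A$ extends to $\mathbb S[U]$. Pushing $W$ slightly upward inside itself gives a map $W\to U$ over $B\times\mathbb R$. The composite to $A$ is homotopic to the original map. So $A$ is a retract of $L_m\mathbb S[U]$.

Choose increasing functions $f_i\ge f_-$, each equal to $f_-$ outside a compact subset of $W$. Arrange that $f_i<h$ wherever $f_i>-5/2$, and that $f_i\to h$ wherever $h>-2$. Over $|t|<2$, the sets $U(f_i)$ increase to $U$.

By ($*$) and compactness, the section of our retraction factors through some $L_m\mathcal S(f_i)$. Take $f=f_i$. For small $\delta_0$, we still have $U(f+\delta_0)\subset U$ over $|t|<2$, and this defines $\beta$. ∎

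### 5.3. Proof of Theorem 5.1

By ($*$) and Lemma 5.3, $L\mathcal S(f_-)=0$. The $\mathfrak f$-points of $f$ form a compact set, since the critical value $-3$ lies below the stop. Apply Theorem 4.2 with $e=\alpha\beta$. Then $\beta_0e\simeq\beta$, so $A$ is a retract of a shift of $L_m\mathbb S[U(G)]$.

Outside a compact set, $G=|x_+|^2-|x_-|^2-3$. Choose $R$ large, and let $\Box$ be the box $|q|,|x_+|,|x_-|<R$. For $C\gg R^2$, put
$$\Omega_1=\big\{(q,x,\theta,r,t):\ (q,x)\in\Box,\ \ |r|<1,\ \ -C<t<G(q,x,\theta)\big\}.$$

Over $|t|<2$ and $|q|<R$, the fibres of $\Omega_1$ and of $U(G)$ are homotopy equivalent. For $|q|\ge R$, the homotopy type of the fibres of $U(G)$ is independent of $t\in(-2,2)$. By ($*$), $L_m\mathbb S[\Omega_1]=L_m\mathbb S[U(G)]$.

We check that the outward conormals of $\Omega_1$ miss the pulled-back stop. On the top face this is Theorem 4.2(2). Conormals that do not involve the top face have $\tau\le0$. At a corner of the top face, a conormal is a positive multiple of $dt-dG$ plus nonnegative multiples of the side conormals.

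For such a covector to lie on the stop, all its fibre components must vanish. This excludes a contribution from the side $|r|=1$. If another side contributes, it forces $x_-=0$, and either $x_+=0$ or $|x_+|=R$. Then $t=-3$ or $t=R^2-3$, and neither value lies in $[-1,1]$.

Embed the annulus with coordinates $(\theta,r)$ in $\mathbb R^2$, so that $\Omega_1\subset\mathbb R^j\times\mathbb R$. Adjoin a floor $\mathbb B\times(-C-1,-C+1)$, where $\mathbb B\subset\mathbb R^j$ is a large ball. The union is the region between two graphs over $\mathbb B$. After rounding corners, it is a ball $\Omega_2$.

The floor lies below the stop, and rounding the convex corners changes conormals arbitrarily little. So $\Omega_2$ is non-characteristic, and $A$ is a retract of a shift of $L_m\mathbb S[\Omega_2]$.

Finally, embed $\Omega_2$ in $M_0\times\mathbb R^j\times\mathbb R$ by the graph of the submersion $\mathbb R^j\to E_m\to M_0$. Let $\Omega$ be a thin tubular neighbourhood, and place its $\mathbb R^j$-coordinates in a chart of $T^j$. A nonzero covector of the stop restricts to a nonzero covector of the pulled-back stop on $\Omega_2$. So $\Omega$ is non-characteristic, and sections over $\Omega$ agree with sections over $\Omega_2$.

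If $F(\Omega)=0$, all deck translates of $F$ are right orthogonal to $A$. Lemma 5.2 gives $F=0$. ∎

## 6. From vanishing to displacement

**Theorem 6.1.** *Let $M$ be a connected manifold. Let $K_1\subset T^*M$ be closed and conic, with compact projection to $M$, and suppose $\mathrm{Sh}^{tw}_{K_1}(M)=0$. Let $K_0\subset T^*M$ be a closed set whose limit set in $S^*M$ misses that of $K_1$.*

*Then, for some $i$ and some transverse Lagrangian planes $\ell_0,\ell_1\subset\mathbb R^{2i}$, a compactly supported Hamiltonian isotopy of $T^*M\times\mathbb R^{2i}\times T^*S^1$ displaces $K_0\times\ell_0\times S^1$ from $K_1\times\ell_1\times S^1$.*

*Proof.* Under fibrewise contraction, $K_0$ approaches the union of the zero section and the cone over its limit set, while $K_0\cap K_1$ remains in a compact set. The conclusion is invariant under rescaling. So it suffices to treat conic $K_0$, with $K_0\cap K_1$ contained in the zero section.

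On $M\times E_m$, put $a(q,v)=q$ and $b(q,v)=u_m(q,v)$. The pair $(a,b)$ is a submersion to $M\times M$, so
$$\mathfrak K_m=\{b^*\xi_1-a^*\xi_0:\ \xi_0\in K_0,\ \xi_1\in K_1\}$$
is closed and conic. The submanifold $\Delta=M\times\{0\}$ is non-characteristic for $\mathfrak K_m$, since $a=b$ on $\Delta$.

**Step 1: vanishing at a finite stage.** Objects of $\mathrm{Sh}_{\mathfrak K_m}$ have compact support along $\Delta$. Since $\Delta$ is non-characteristic, the functor $F\mapsto\Gamma(\Delta;F|_\Delta)$ is a shift of $\operatorname{Hom}(\mathbb S_\Delta,F)$. Let $D_m\in\mathrm{Sh}_{\mathfrak K_m}$ corepresent it.

The universal sections give maps $D_m\to D_{m+1}|_{M\times E_m}$. The sheaves
$$\operatorname*{colim}_{m'}\ D_{m'}|_{M\times E_m}$$
form a system compatible with restriction. Restrict this system to $\{q\}\times E_m$. By [KS, Corollary 6.4.4], its microsupport lies in the pullback of $K_1$. Lemma 3.2, with base point $q$, shows that it vanishes.

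This holds for every $q$, so the whole system is zero. By compactness of supports, the universal section vanishes at some finite stage $m$. That section corresponds to the identity of $D_m$, so $D_m=0$. Thus $\mathbb S_\Delta$ is left orthogonal to $\mathrm{Sh}_{\mathfrak K_m}$.

**Step 2: a generating function.** Embed $M$ properly in $\mathbb R^N$, and put $B=\mathbb R^N\times E_m$. Let $\mathfrak K^+\subset T^*B$ consist of the covectors over $M\times E_m$ whose restrictions lie in $\mathfrak K_m$. Take
$$\mathfrak f=\{(\xi,\tau):\tau>0,\ \xi\in\mathfrak K^+\},\qquad f(q,v,x)=\langle v,x\rangle.$$

The $\mathfrak f$-points of $f$ have $v=x=0$ and $q$ in the projection of $K_1$, so they form a compact set. We have
$$\mathcal S(f)=\mathbb S_{\{v=0\}}\boxtimes\mathbb S_{[0,\infty)}[-1].$$
The first factor is left orthogonal to $\mathrm{Sh}_{\mathfrak K^+}$ by Step 1. The second is left orthogonal to sheaves with $\tau\le0$ on their microsupport. By (S3), $L\mathcal S(f)=0$.

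Apply Theorem 4.2 with $f_-=f$ and $e=0$, and restrict the resulting $G$ to $q\in M$. Outside a compact set, $G$ equals $Q=\langle v,x\rangle+Q'(x')$. Pull back $K_0$ by $a$ and $K_1$ by $b$ to the cotangent bundle of the domain of $G$. The absence of $\mathfrak f$-points says that
$$(a^*K_0-dG)\cap b^*K_1=\emptyset.$$

So translation by $-d(G-Q)$ displaces $a^*K_0-dQ$ from $b^*K_1$. Its Hamiltonian has compact support in the base. Cut it off slowly at large momenta. This creates no intersections, because $a^*T^*M$ and $b^*T^*M$ meet only in the zero section, while the cut-off flow changes momenta by a bounded amount.

**Step 3: straightening.** The variables $x'$ contribute two transverse Lagrangian planes, and $\theta$ contributes the zero section of $T^*S^1$ to both sets. For the remaining variables, let $\zeta$ be the momentum of $x$, and regard $(q,v,\zeta)$ as base coordinates.

The first set is then $a^*K_0$ plus the conormal of $\{v+\zeta=0\}$. The second is $b^*K_1$ plus the conormal of $\{\zeta=0\}$. Replace $q$ by
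$$\tilde q=b(q,v+\zeta).$$
This is a global change of coordinates. It agrees with $a$ on the first submanifold and with $b$ on the second. The two sets become
$$K_0\times N^*\{v+\zeta=0\}\qquad\text{and}\qquad K_1\times N^*\{\zeta=0\},$$
and these conormal planes are transverse. Conjugating the isotopy of Step 2 completes the proof. ∎

## 7. Proofs of the main results

### 7.1. Proof of Theorem B

Take $\Omega\subset M=M_0\times T^j\times\mathbb R$ from Theorem 5.1. Shrink $\Omega$ to a point $x_0$, and extend the resulting isotopy of its conormal to a compactly supported contact isotopy. This carries $\Lambda\times T^j$ to a set $\Lambda'$ that misses $S^*_{x_0}M$. Its quantization carries $\mathbb S_\Omega$ to a shifted skyscraper at $x_0$.

Let $O$ be a small ball about $x_0$ whose closure misses the projection of $\Lambda'$. By Theorem 5.1 and (3.1), the closed conic set
$$K_1=(M_c\setminus O)\cup\operatorname{cone}(\Lambda')$$
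supports no nonzero twisted sheaf.

**Removing a handle.** Put $\widehat Z_1=\widehat Y\times T^*S^k$. Use the Liouville form on $T^*S^k$ associated with the north–south flow, so that it restricts to the radial form on $T^*\mathbb R^k=\mathbb C^k$. Proposition 2.6 identifies the open subset $\widehat Y\times\mathbb C^k$ with $T^*M$.

A sequence in this open set that converges to a point over $\infty\in S^k$ accumulates, in the ideal boundary, only on $\Lambda'$. In particular, the part of $T^*M$ over $\overline O$ is closed in $\widehat Z_1$.

Change the Liouville form by a compactly supported exact form so that it equals $\lambda_V$ on $T^*M$. Then add to $V$ a small vector field that contracts $O$ to $x_0$, is linear near $x_0$, and vanishes outside $O$. These changes are Liouville homotopies of $\widehat Z_1$. The core is now
$$M_c\cup\operatorname{cone}(\Lambda')\cup\big(c(Y)\times\{\infty\}\big).$$

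The point $x_0$ is a hyperbolic zero with stable manifold $O$. Removing $O$ from the core leaves a compact invariant set
$$c'=K_1\cup\big(c(Y)\times\{\infty\}\big)$$
that attracts its neighbourhood under the backward flow. It is the core of a subdomain $Z_1'$. The only complete orbit in the complementary cobordism is $x_0$. So $Z_1$ is obtained from $Z_1'$ by attaching one Weinstein handle, of index $\dim M\ge3$.

**Displacing the remainder.** Choose a Morse function $h$ on $S^k$ whose critical points lie in $\mathbb R^k$. Let $K_0$ be the product of $c(Y)$ with the cotangent fibres at those points. Its ideal boundary misses $\Lambda'$, so Theorem 6.1 applies. The isotopy it provides extends by the identity to $\widehat Z_1\times\mathbb R^{2i}\times T^*S^1$.

Choose a Morse function $h'$ on $T^i$. At each critical point, identify $\ell_1$ with the zero section and $\ell_0$ with the cotangent fibre. After a symplectic rescaling that preserves both planes, the support of our isotopy fits over a small neighbourhood of that point.

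Apply the inverse isotopy at every critical point. This moves $c'\times T^i\times S^1$ to a compact set $C$ that misses
$$c(Y)\times\bigcup_{w\in\operatorname{Crit}(h+h')}T^*_w(S^k\times T^i)\times S^1 .$$
For large $R$, translation by $R\,d(h+h')$ therefore moves the original core $c(Y)\times S^k\times T^{i+1}$ off $C$. So $c'\times T^{i+1}$ can be displaced from a neighbourhood of the original core.

It can also be moved into that neighbourhood. Indeed, follow the modified Liouville flow forward, which preserves it, and then the original flow backward for the same time. The composite is a Hamiltonian isotopy. Hence $c'\times T^{i+1}$ is displaceable from itself.

Take $Z=Z_1\times D^*T^{i+1}$ and $Z'=Z_1'\times D^*T^{i+1}$, using a Weinstein structure on the last factor whose core is the zero section. ∎

### 7.2. Proof of Theorem A

That (1) implies (2) is Recollection 2.1(a).

Assume (2). Then $\mathcal C(X)$ is compactly generated by Proposition 3.4. Suppose $j$ is the largest degree in which $H^j(X;\mathcal L)\ne0$ for some $\mathcal L$. Twisting by the orientation sheaf of $P$, we find that $X\times P$ has nonzero cohomology in degree $j+\dim P$. A Weinstein manifold is half-dimensional, so $j\le n$. This proves (3).

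Assume (3). The domain $Z$ of Theorem B is half-dimensional, and Proposition 2.5 gives (1), with $P$ of the stated form. ∎

### 7.3. Proof of Corollary 1.5

The manifold $P=S^k\times T^l\times P_0$ is stably parallelizable. So for large $r$ there are codimension zero embeddings
$$D^{\dim P+r}\to P\times D^r\to D^{\dim P+r}$$
whose composite is isotopic to the identity. Apply $\widehat X\times T^*(-)$. The composite becomes a strict sectorial equivalence, which is invertible in $\mathcal L\mathrm{iou}^\diamond$ [LST]. Thus $X$ is a retract of $\widehat X\times T^*P$, placed in the appropriate stabilization degree. This manifold is Weinstein by Theorem A. ∎

### 7.4. Proof of Corollary 1.6

As $X$ is contractible, we may take $M_0$ to be Euclidean and $k$ large, and the twisting is trivial. It suffices to show that $\mathcal C(X)=0$.

By Gromov's $h$-principle, the embedding $\widehat X\times\mathbb C^{k-1}\to T^*M_0=\mathbb C^n\times\mathbb C^{k-1}$ is isotopic, near $X\times\{0\}$, to the product of the given embedding with the identity. Choose $\Sigma$ small enough to lie over this neighbourhood.

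Keeping $\Sigma$ fixed, conjugate the embedding of $X$ by the Liouville flows, so that $c(X)$ lands in an arbitrarily small ball. These isotopies lift to contact isotopies near $\Lambda$ and preserve its Reeb chords. So we may assume that each $F\in\mathcal C(X)$ is supported in $|q_1|\le\rho$, with microsupport in $|\xi_1|\le\rho\tau$, where $6\rho^2$ is less than the shortest chord of $\Sigma$.

Translation by either of the vectors $(\pm3\rho,3\rho^2)$ in the $(q_1,t)$-plane is nonnegative on this microsupport. Hence the continuation map for translation by $6\rho^2$ in $t$ factors through a translate of $F$ with disjoint support. That map is null, so $F=0$ by Lemma 3.3(1). ∎
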